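\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\CA{{\mathcal A}}
\def\CB{{\mathcal B}}
\def\CH{{\mathcal H}}
\def\CO{{\mathcal O}}
\def\mZ{{\mathbb Z}}
\def\mQ{{\mathbb Q}}
\def\mR{{\mathbb R}}
\def\mF{{\mathbb F}}
\def\mG{{\mathbb G}}
\def\mfm{{\mathfrak m}}
\def\perf{{\rm perf}}
\def\sep{{\rm sep}}
\def\End{{\rm End}}
\def\Aut{{\rm Aut}}
\def\Pic{{\rm Pic}}
\def\h{{\widehat h}}
\def\Le#1{{\rm(L}_{#1}{\rm)}}
\def\beginProof{\par{\bf Proof }}
\def\endProof{\hfill$\square$\par\smallskip}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}

\begin{document}

\title{On the heights of inseparable points of an abelian variety over a function field of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a semistable abelian variety over the function field $K$ of a curve over an algebraically closed field of characteristic $p$. R\"ossler showed that $A(K^\perf)$ is finitely generated if the Hodge bundle of $A$ is ample. Under the same hypothesis we prove a Lehmer inequality over $K^\perf$: a point of infinite order and of degree $d$ over $K^\perf$ has canonical height at least $c/d^3$, whatever its degree of inseparability. The exponent can be lowered to $2$ for abelian schemes and for elliptic curves, and for elliptic curves this is optimal. Over $\bar\mF_p$, we show that the inequality, the ampleness of the Hodge bundle up to isogeny and finite generation over all finite extensions of $K^\perf$ are equivalent. The method also proves Lehmer's conjecture for elliptic curves over $K$.
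\end{abstract}

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $S$ is a smooth, proper, connected curve of genus $q$ over $k$, and $K$ is the function field of $S$. Inside an algebraic closure $\bar K$ we have the separable closure $K^\sep$ and the perfection $K^\perf=\cup_\ell K^{p^{-\ell}}$.

For a vector bundle $V$ on $S$, let $\mu_{\min}(V)$ and $\mu_{\max}(V)$ be its extreme Harder--Narasimhan slopes. If $F_S$ denotes the absolute Frobenius of $S$, we put
$$
\bar\mu_{\min}(V):=\lim_{n\to\infty}p^{-n}\mu_{\min}(F_S^{n,*}V),
$$
and we define $\bar\mu_{\max}(V)$ in the same way. By \cite{Ba}, $V$ is ample exactly when $\bar\mu_{\min}(V)>0$.

Let $A$ be an abelian variety of dimension $g\geqslant1$ over $K$. Let $\CA$ be the identity component of its N\'eron model over $S$. The Hodge bundle $\omega=\omega_\CA$ is the restriction of $\Omega^1_{\CA/S}$ to the zero section. Fix a symmetric very ample line bundle $L$ on $A$ and let $\h$ be the associated N\'eron--Tate height on $A(\bar K)$.

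R\"ossler \cite[Th.~1.1]{R1} proved that $A(K^\perf)=A(K^{p^{-\ell}})$ for some $\ell$ if $\CA$ is semiabelian and $\omega$ is ample. The case of elliptic curves is due to Ghioca \cite{Gh}, and further cases of finite generation are in \cite{R2} and \cite{Yu}. Finite generation can fail for ordinary abelian varieties without isotrivial factors \cite{He}. For constant fields algebraic over $\mF_p$, Ambrosi \cite{Am} gave a necessary and sufficient condition in terms of $\End(A)\otimes\mQ_p$.

Up to torsion, R\"ossler's theorem says that the heights of the points of infinite order in $A(K^\perf)$ stay away from $0$. We extend this statement to the whole of $A(\bar K)$. For $P\in A(\bar K)$, let $d(P)$ and $\iota(P)$ be the separable and the inseparable degree of $K(P)|K$. Thus
$$
d(P)=[K^\perf(P):K^\perf].
$$
We say that $A$ {\it satisfies} $\Le\kappa$ if there is $c>0$ such that
$$
\h(P)\geqslant c\cdot d(P)^{-\kappa}\qquad\textrm{for all $P\in A(\bar K)$ of infinite order.}
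$$
The right-hand side involves neither $\iota(P)$ nor the genus of $K(P)$.

\begin{theor}\label{th1}
Suppose that $\CA$ is semiabelian and that $\omega$ is ample.
\begin{itemize}
\item[\rm(a)] $A$ satisfies $\Le3$.
\item[\rm(b)] $A$ satisfies $\Le2$ in each of the following cases:
\begin{itemize}
\item[--] $\CA$ is an abelian scheme;
\item[--] $A$ is an elliptic curve;
\item[--] $k=\bar\mF_p$ and some closed fibre of $\CA$ is a supersingular abelian variety.
\end{itemize}
\item[\rm(c)] Let $\kappa\geqslant2$. If the inequality in $\Le\kappa$ holds for the points of infinite order in $A(K^\sep)$, then $A$ satisfies $\Le\kappa$.
\end{itemize}
\end{theor}

The number $2$ is optimal. Suppose that $A$ has an abelian subvariety $B$ of $p$-rank one, for instance a non-isotrivial elliptic curve. Choose $P_0\in B(\bar K)$ of infinite order and $P_n\in B(\bar K)$ with $p^nP_n=P_0$. Then $d(P_n)\leqslant p^nd(P_0)$ and $\h(P_n)=p^{-2n}\h(P_0)$, so $\Le\kappa$ fails for every $\kappa<2$. We have not been able to decide whether $\Le2$ always holds under the hypotheses of Theorem \ref{th1}. By (c), this is now a question about separable points alone.

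Theorem \ref{th1} cannot be obtained by bounding $\iota(P)$. On an elliptic curve in Weierstrass form, take the points with abscissa $z^{1/p^n}$, where $z\in K\setminus K^p$. They have bounded height and $d(P)\leqslant2$, but $\iota(P)\geqslant p^n$.

Over $\bar\mF_p$, the hypothesis of ampleness is the weakest possible one, both in Theorem \ref{th1} and in R\"ossler's theorem.

\begin{theor}\label{th2}
Suppose that $k=\bar\mF_p$. The following conditions are equivalent.
\begin{itemize}
\item[\rm(i)] $A(K'^{\,\perf})$ is finitely generated for every finite extension $K'|K$.
\item[\rm(ii)] Over some finite extension of $K$, the variety $A$ is isogenous to an abelian variety with semiabelian reduction and ample Hodge bundle.
\item[\rm(iii)] $A$ satisfies $\Le3$.
\item[\rm(iv)] No abelian variety isogenous to $A_{\bar K}$ has a purely inseparable self-isogeny of degree $>1$.
\end{itemize}
If $A$ has potentially good reduction everywhere, or has a supersingular closed fibre, they are also equivalent to $\Le2$.
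\end{theor}

The equivalence of (i) and (iv) is in substance Ambrosi's criterion, and our proof of it uses no $p$-adic cohomology. Yuan \cite[Th.~1.1]{Yu} constructed isogenies to varieties with ample Hodge bundle, up to a constant factor, when the base is the projective line over a finite field.

\begin{cor}\label{cor}
$A$ satisfies $\Le3$ in each of the following cases:
\begin{itemize}
\item[\rm(a)] $A$ is ordinary and some closed fibre of $\CA$ is an abelian variety of $p$-rank $0$;
\item[\rm(b)] $k=\bar\mF_p$, $\End(A_{\bar K})=\mZ$ and the $p$-rank of $A$ is positive.
\end{itemize}
\end{cor}

We give two applications to the classical Lehmer problem, in which the full degree $[K(P):K]$ is used.

\begin{prop}\label{ell}
Let $A$ be an elliptic curve with $j(A)\notin k$. There is $c>0$ such that every $P\in A(\bar K)$ of infinite order satisfies
$$
\h(P)\geqslant\frac{c}{d(P)\cdot\min\{d(P),\iota(P)\}}\geqslant\frac{c}{[K(P):K]}.
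$$
\end{prop}

\begin{prop}\label{all}
Let $A$ be any abelian variety over $K$. There is $c>0$ such that $\h(P)\geqslant c\,[K(P):K]^{-3}$ for every $P\in A(\bar K)$ with $\h(P)\neq0$.
\end{prop}

Proposition \ref{ell} contains the elliptic Lehmer conjecture over $K$; for isotrivial curves and points of non-zero height, that conjecture is elementary. The best published bound that we know is $c\,[K(P):K]^{-2}$, due to Hindry and Silverman \cite{HS}. The exponent $1$ was announced for finite constant fields in a preprint of Pacheco \cite{Pa}, which we do not use. In higher dimension, Looper \cite{Lo} obtained a polynomial bound whose exponent grows linearly with $g$.

The starting point of our proofs is the differential that R\"ossler, following Kim \cite{Ki}, attaches to an inseparable point. If $\omega$ is ample and $\iota(P)$ is large, it forces the separable part of $K(P)|K$ to be very ramified. The conjugates of $P$ are then close to each other, and multiplication by a power of $p$ brings them closer still. A determinant converts this into a lower bound for $\h(P)$.

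Several of our devices have models over number fields: Dobrowolski's Frobenius congruence \cite{Do} and its determinantal form \cite{CS}, the use of a supersingular place \cite{Ha}, and the strengthening of congruences by $p$-th powers \cite{ADZ}. The proof of Theorem \ref{th2} modifies the quotient process of \cite{R2} and \cite{Yu}: we cut the Harder--Narasimhan filtration at a large gap rather than at slope $0$.

\section{Proofs of \ref{th1}--\ref{all}}

The letter $c$ denotes positive constants that depend on $K$, $A$ and $L$ but not on the points considered. Its value may change from line to line.

A finite extension of $K$ changes $d(P)$, $\iota(P)$ and $\h(P)$ by bounded factors, and a change of $L$ changes $\h(P)$ by a bounded factor. If $f$ is an isogeny defined over $K$, then $d(f(P))\leqslant d(P)$ and $\h(P)\geqslant c\,\h(f(P))$. Hence $\Le\kappa$ is independent of $L$ and is invariant under finite extensions and under isogenies.

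In subsections \ref{sdet}--\ref{ssep} we suppose that $\CA$ is semiabelian. We write $E\subset S$ for the finite set of points where the fibre of $\CA$ is not proper.

\subsection{A determinant inequality}\label{sdet}

Let $x\in S$ be a closed point. Let $K_x=k((z))$ be the completion of $K$ at $x$ and let $\bar K_x$ be an algebraic closure. Let $v$ be its valuation with $v(z)=1$, put $|\cdot|=\exp(-v(\cdot))$, and let $\mfm$ be the maximal ideal of the valuation ring of $\bar K_x$. Coordinates on the formal group of $\CA$ over $k[[z]]$ identify the kernel of reduction $A^+\subset A(\bar K_x)$ with $\mfm^g$.

An {\it arc} at $x$ is a map
$$
\mfm\to A(\bar K_x),\qquad t\mapsto a+\gamma(t).
$$
Here $a\in A(\bar K_x)$, and $\gamma$ is a $g$-tuple of power series without constant term, with coefficients in the ring of integers of a finite extension of $K_x$.

Let $\Sigma\subset A(\bar K)$ be a non-empty finite set, stable under $\Aut(\bar K|K)$. Its image in $A(\bar K_x)$ does not depend on the $K$-embedding $\bar K\to\bar K_x$. A {\it covering} of $\Sigma$ at $x$ consists of
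\begin{itemize}
\item[--] a partition of this image into blocks;
\item[--] an arc for each block;
\item[--] for each point $Q$, a parameter $t_Q\in\mfm$ which the arc of its block sends to $Q$.
\end{itemize}
The {\it weight} of the covering is $\sum v(t_Q-t_{Q'})$, where $(Q,Q')$ runs over the ordered pairs of distinct points in a common block. We define
$$
\partial(\Sigma):=\frac1{\#\Sigma}\sum_{x}\ \sup\{\textrm{weights of the coverings of $\Sigma$ at $x$}\}.
$$

\begin{prop}\label{det}
There is $c>0$ such that
$$
\max_{Q\in\Sigma}\h(Q)\geqslant c\cdot\frac{\min\{1,\partial(\Sigma)\}^2}{\#\Sigma}
$$
for every $\Sigma$ as above in which no two distinct points differ by a point of $p$-power order.
\end{prop}

We shall use N\'eron's canonical metrics on rigidified line bundles (see \cite[9.5]{BG} and \cite[chap.~III]{MB}). Suppose that the objects under consideration are defined over a finite extension $K'|K$. We view a place $u$ of $K'$ above $x$ as an embedding into $\bar K_x$, and we give it the weight $n_u=[K'_u:K_x]/[K':K]$. The weights above each $x$ add up to $1$. The facts we need are the following.
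\begin{itemize}
\item[(1)] The canonical metrics are bounded. They are compatible with tensor products and with pull-backs by homomorphisms. The pull-back of a canonical metric by a translation is canonical up to a constant factor.
\item[(2)] On the integral points of $\CA$, the canonical metric of a line bundle is the one defined by its rigidified extension to $\CA$.
\item[(3)] If $\xi$ is a non-zero vector in the fibre of $L$ at $Q$, then $\h(Q)=-\sum_un_u\log\|\xi\|_u$.
\end{itemize}
For a non-zero global section $\sigma$ of a rigidified line bundle on $A_{\bar K}$, put
$$
H(\sigma):=\sum_un_u\log\sup\|\sigma\|_u,
$$
where the supremum is taken over $A(\bar K_x)$. By the product formula, $H(\sigma)$ is unchanged when $\sigma$ is multiplied by a non-zero scalar.

\begin{lemma}\label{small}
There is $C\geqslant1$ such that, for every $n$ prime to $p$, the space $H^0(A_{\bar K},L^{\otimes n^2})$ is spanned by sections $\sigma$ with $H(\sigma)\leqslant C$.
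\end{lemma}

\beginProof (of \ref{small}).
Let $C\geqslant1$ be an upper bound for $H$ on a basis of $H^0(A,L)$. We have $L^{\otimes n^2}\simeq[n]^*L$, and $[n]_*\CO$ is the direct sum of the line bundles $\alpha\in\Pic^0(A_{\bar K})[n]$. Therefore
$$
H^0(A_{\bar K},L^{\otimes n^2})=\bigoplus_\alpha\,[n]^*H^0(A_{\bar K},L\otimes\alpha).
$$
Since $L$ is ample, each $L\otimes\alpha$ is isomorphic to the translate of $L$ by a torsion point $a$. By (1) and (3), translation by $a$ changes $H$ by $\h(a)=0$. Pull-back by $[n]$ does not change $H$ either.
\endProof

\beginProof (of \ref{det}).
Let $N=\#\Sigma$, $\eta=\max_\Sigma\h$ and $\partial=\partial(\Sigma)$. Choose $n$ prime to $p$ with $N\leqslant n^2\leqslant9N$, and let $j\geqslant0$.

The $N$ points $p^jQ$, for $Q\in\Sigma$, are distinct. Since $L$ is very ample, they impose independent conditions on $L^{\otimes n^2}$. By Lemma \ref{small} there are sections $\sigma_1,\dots,\sigma_N$ of $L^{\otimes n^2}$ with $H(\sigma_i)\leqslant C$ and
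$$
\Delta:=\det\big(\sigma_i(p^jQ)\big)_{i,Q}\neq0 .
$$
The vector $\Delta$ lies in the tensor product of the fibres of $L^{\otimes n^2}$ at the points $p^jQ$. Hence (3) gives
\begin{equation}\label{upper}
-\sum_un_u\log\|\Delta\|_u=n^2p^{2j}\sum_{Q\in\Sigma}\h(Q)\leqslant9N^2p^{2j}\eta .
\end{equation}

Let $u$ be a place above $x$, and consider a covering of $\Sigma$ at $x$ of weight $\rho$. We claim that
\begin{equation}\label{local}
-\log\|\Delta\|_u\geqslant\tfrac12p^j\rho-\sum_i\log\sup\|\sigma_i\|_u .
\end{equation}
Take a block, with arc $a+\gamma(t)$. Multiplication by $p$ factors through the relative Frobenius morphism. So $[p^j]\gamma(t)=\gamma_j(t^{p^j})$, where $\gamma_j$ again has integral coefficients and no constant term.

By (1) and (2), the bundle $L^{\otimes n^2}$ has a frame of constant norm $b$ on $p^ja+A^+$, in which $\sigma_i$ is a power series in the formal coordinates. By Cauchy's inequalities, its coefficients have absolute value at most $b^{-1}\sup\|\sigma_i\|_u$. Thus for $Q$ in the block we may write
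$$
\sigma_i(p^jQ)=f_i\big(t_Q^{p^j}\big),
$$
where $f_i$ is a power series in one variable whose coefficients obey the same bound.

A maximal minor of the columns of this block is then an alternating power series in the quantities $t_Q^{p^j}$. It is therefore divisible by their Vandermonde product, with the same bound on the coefficients of the quotient. This product is $\prod(t_Q-t_{Q'})^{p^j}$, taken over the unordered pairs in the block. Laplace's expansion of $\Delta$ along the blocks now gives \eqref{local}.

We sum \eqref{local} over $u$, take the supremum over the coverings, and compare with \eqref{upper}. After division by $N$ we obtain
$$
\tfrac12p^j\partial\leqslant C+9Np^{2j}\eta .
$$
We may suppose that $\partial_1:=\min\{1,\partial\}$ is positive. Let $j$ be the least integer with $p^j\partial_1\geqslant4C$. Then $p^j\leqslant4Cp/\partial_1$ and $C\leqslant9Np^{2j}\eta$. Hence $\eta\geqslant\partial_1^2/(144\,Cp^2N)$.
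\endProof

\subsection{Ramification and inseparability}\label{sram}

Let $P\in A(\bar K)$, and write $d=d(P)$ and $\iota=\iota(P)$. Let $\Sigma_P$ be the set of the $d$ conjugates of $P$, and put $\partial(P):=\partial(\Sigma_P)$.

Let $K_1$ be the separable closure of $K$ in $K(P)$, and let $S_1\to S$ be the corresponding cover. Since $K_1$ is a function field in one variable over a perfect field, we have $K(P)=K_1^{1/\iota}$. As $[\iota]$ factors through the corresponding power of Frobenius, we also have $\iota P\in A(K_1)$.

We identify the places $w$ of $K(P)$ with the closed points of $S_1$. Let $e_w$ and $\delta_w$ be the ramification index and the different exponent of $S_1\to S$ at $w$. Let $\CO_w$ be the completed valuation ring of $K(P)$ at $w$. We put
$$
\delta'_w:=\begin{cases}\delta_w&\textrm{if }P\in\CA(\CO_w),\\ \delta_w-(e_w-1)&\textrm{otherwise.}\end{cases}
$$
These numbers are non-negative, and the second case occurs only above $E$. Finally, fix an integer $N_0\geqslant1$ that kills the component groups of the N\'eron model of $A$ over $S$.

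\begin{lemma}\label{ram}
We have
$$
\partial(P)\geqslant\frac1{d\iota}\sum_w\delta'_w .
$$
Moreover, $N_0e_w\iota P\in\CA(\CO_w)$ for every $w$.
\end{lemma}

\beginProof (of \ref{ram}).
Fix $x$. The conjugates of $P$ in $A(\bar K_x)$ are distributed among the places $w$ above $x$, and $e_w$ of them belong to $w$. It is enough to cover these $e_w$ points with weight $\delta'_w/\iota$.

Write $\CO_w=k[[\pi]]$, and let $\pi_1,\dots,\pi_{e_w}\in\mfm$ be the conjugates of $\pi$ over $K_x$. They have valuation $1/(e_w\iota)$. Since $\pi^\iota$ is a uniformizer of the completion of $K_1$ at $w$, the formula for the discriminant gives
\begin{equation}\label{disc}
\sum_{i\neq l}v(\pi_i-\pi_l)=\delta_w/\iota .
\end{equation}

Suppose first that $P\in\CA(\CO_w)$. Lift the reduction of $P$ to a point $a\in\CA(k[[z]])$. Then $P=a+\gamma(\pi)$, where $\gamma$ is a tuple of power series over $k$ without constant term. The conjugates of $P$ are the points $a+\gamma(\pi_i)$. They lie on one arc, and the weight is given by \eqref{disc}.

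In general we use Raynaud's uniformization \cite[par.~1]{BL}. Over $K_x$, it presents $A$ as the rigid analytic quotient of a semiabelian variety by a lattice. This semiabelian variety extends over $k[[z]]$ to an extension of an abelian scheme by a torus, with the same formal completion as $\CA$. The torus and the lattice are split, because $k$ is algebraically closed.

Consequently there is a cocharacter of the torus, inducing an analytic homomorphism $\lambda:\mG_m\to A$ over $K_x$, such that $P-\lambda(\pi)\in\CA(\CO_w)$. The map $\lambda$ sends units to integral points of $\CA$, and $t\mapsto\lambda(1+t)$ is an arc. We may thus write $P=\lambda(\pi)+a+\gamma(\pi)$ with $a$ and $\gamma$ as before. The conjugates of $P$ are the points
$$
P_i=\lambda(\pi_i)+a+\gamma(\pi_i).
$$
Put $P_i$ and $P_l$ in the same block if $\pi_i/\pi_l\in1+\mfm$. On the block of $P_1$, say, write $\pi_i=\pi_1(1+t_i)$. Then $P_i$ is the value at $t_i$ of the arc
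$$
t\mapsto P_1+\lambda(1+t)+\gamma(\pi_1(1+t))-\gamma(\pi_1),
$$
where the sums are taken in $A$. The number $v(\pi_i-\pi_l)-1/(e_w\iota)$ equals $v(t_i-t_l)$ if $P_i$ and $P_l$ are distinct points of one block, and it vanishes if they lie in different blocks. By \eqref{disc}, the weight is $(\delta_w-e_w+1)/\iota$, as required.

For the last assertion, note that $\pi^{e_w\iota}/z$ is a unit. So $e_w\iota P$ is congruent modulo $\CA(\CO_w)$ to the point $\lambda(z)\in A(K_x)$, and $N_0\lambda(z)\in\CA(k[[z]])$.
\endProof

\begin{lemma}\label{insep}
If $\iota>1$, then
$$
\partial(P)\geqslant\frac1{d\iota}\sum_w\delta'_w\geqslant\bar\mu_{\min}(\omega)-\frac{2q-2+\#E}{\iota}.
$$
\end{lemma}

\beginProof (of \ref{insep}).
We use \cite[Lemma 2.1]{R1}: a point of $A(K^{p^{-n}})\setminus A(K^{p^{-n+1}})$, with $n\geqslant1$, induces by pull-back of differentials a non-zero morphism
$$
F_S^{n,*}\omega\to\Omega^1_{S/k}(E).
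$$
In \cite{R1} the variety is principally polarized. The general case follows by applying that result to the point $(P,0,\dots,0)$ of $(A\times A^\vee)^4$. This variety is principally polarized and has the same bad fibres as $A$, and the resulting morphism factors through the first summand of its Hodge bundle.

We apply this over $S_1$. Let $E_1$ be the reduced inverse image of $E$. The pull-back of $\omega$ to $S_1$ has $\bar\mu_{\min}$ equal to $d\,\bar\mu_{\min}(\omega)$. By Hurwitz's formula,
$$
\iota d\,\bar\mu_{\min}(\omega)\leqslant\deg\Omega^1_{S_1/k}(E_1)=d(2q-2)+\sum_w\delta_w+\#E_1 .
$$
Furthermore,
$$
\sum_w(\delta_w-\delta'_w)\leqslant\sum_{w\in E_1}(e_w-1)=d\cdot\#E-\#E_1 .
$$
This gives the second inequality. The first one is Lemma \ref{ram}.
\endProof

{\bf Remark.} If $d=1$, all the $\delta'_w$ vanish. Lemma \ref{insep} then bounds $\iota$ when $\omega$ is ample, which is R\"ossler's theorem.

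Call $P$ {\it reduced} if no two distinct conjugates of $P$ differ by a torsion point. Call it {\it $p$-reduced} if no two differ by a point of $p$-power order. A non-zero multiple of a reduced point is reduced and has the same number of conjugates. The same holds for $p$-reduced points and multiplication by powers of $p$.

\begin{prop}\label{key}
Suppose that $\omega$ is ample. There are $c>0$ and a power $\iota_0$ of $p$ such that $\h(P)\geqslant c/d(P)$ for every $p$-reduced point $P$ with $\iota(P)>\iota_0$.
\end{prop}

\beginProof (of \ref{key}).
For large $\iota_0$, Lemma \ref{insep} gives $\partial(P)\geqslant\bar\mu_{\min}(\omega)/2>0$. Apply Proposition \ref{det} to $\Sigma_P$.
\endProof

A standard trace argument reduces arbitrary points to reduced ones.

\begin{lemma}\label{trace}
For every $P\in A(\bar K)$ there are an integer $n\geqslant1$ and a reduced point $P'$ such that $d(P')=d(P)/n$ and $\h(P')=n^2\h(P)$. If $P\in A(K^\sep)$, then $P'\in A(K^\sep)$.
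\end{lemma}

\beginProof (of \ref{trace}).
Divide $\Sigma_P$ into classes modulo torsion. The group $\Aut(\bar K|K)$ permutes the classes transitively, so they all have the same cardinality $n$. Let $P'$ be the sum of the points in the class of $P$. Its conjugates are the sums of the various classes. The sum of the class of $Q$ is congruent to $nQ$ modulo torsion, so distinct classes have incongruent sums.
\endProof

\subsection{Separable points}\label{ssep}

In this subsection we do not assume that $\omega$ is ample.

\begin{prop}\label{sep}
There is $c>0$ such that the following holds for every $P\in A(K^\sep)$ with $\h(P)>0$, where $d=d(P)$.
\begin{itemize}
\item[\rm(a)] If $P$ is reduced, then $\h(P)\geqslant c/d^3$.
\item[\rm(b)] If $\CA$ is an abelian scheme, then $\h(P)\geqslant c/d$.
\item[\rm(c)] Suppose that $S$ and $\CA$ come by base change from a finite subfield of $k$, and that some closed fibre of $\CA$ is a supersingular abelian variety. If $P$ is $p$-reduced, then $\h(P)\geqslant c/d$.
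\end{itemize}
\end{prop}

\beginProof (of \ref{sep}).
Suppose first that $S_1\to S$ is unramified above $E$. By Lemma \ref{ram}, the point $N_0P$ extends to an $S$-morphism $S_1\to\CA$. By (2) and (3), the number $d\cdot\h(N_0P)$ is the degree of a line bundle on $S_1$. Hence $\h(P)\geqslant1/(N_0^2d)$. This proves (b), and it proves (a) in this case.

To finish the proof of (a), let $w$ be a place with $e_w\geqslant2$ and put $Q=N_0e_wP$. The point $Q$ is reduced and has $d$ conjugates, so $K(Q)=K(P)$. By Lemma \ref{ram} we have $Q\in\CA(\CO_w)$, and the same lemma, applied to $Q$, gives
$$
\partial(Q)\geqslant\frac{\delta_w}{d}\geqslant\frac{e_w-1}{d}\geqslant\frac{e_w}{2d}.
$$
The last number is at most $1$. By Proposition \ref{det},
$$
N_0^2e_w^2\,\h(P)=\h(Q)\geqslant c\,\frac{e_w^2}{d^3},
$$
and (a) follows on cancelling $e_w^2$.

We turn to (c). Let $k_0$ be the finite field, and let $K_0$ be the function field of the model of $S$ over $k_0$. We may suppose that $L$ is defined over $K_0$. The supersingular locus is defined over $k_0$. After enlarging $k_0$, we may therefore suppose that it contains a $k_0$-rational point $x$, that $\#k_0=m^2$, and that the Frobenius endomorphism of $\CA_x$ over $k_0$ is multiplication by $m$.

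If $\partial(P)\geqslant1/4$, we conclude by Proposition \ref{det}. Otherwise Lemma \ref{ram} gives
$$
\sum_{w|x,\ e_w\geqslant2}e_w\leqslant2\sum_{w|x}\delta_w<\frac d2 .
$$
So at least $d/2$ conjugates of $P$ lie in $A(K_x)=\CA(k[[z]])$. Here we choose the uniformizer $z$ in $K_0$.

Let $\varphi$ be the automorphism of $k((z))$ that raises the coefficients to the power $m^2$. Extend it to $\bar K_x$, and embed $\bar K$ in $\bar K_x$. Then $\varphi$ fixes $K_0$ and preserves $K$ and $\bar K$. It therefore acts on $A(\bar K)$, preserves $\h$, and permutes the orbits of $\Aut(\bar K|K)$. Consider
$$
\Sigma:=m\Sigma_P\cup\varphi(\Sigma_P).
$$
Each of these two orbits has $d$ elements, no two of which differ by a point of $p$-power order. Their points have heights $m^2\h(P)$ and $\h(P)$ respectively, so a point of the first orbit never differs from a point of the second by torsion. Thus $\#\Sigma=2d$ and Proposition \ref{det} applies to $\Sigma$.For $Q\in\Sigma_P\cap A(K_x)$, the points $\varphi(Q)$ and $mQ$ have the same reduction. Their difference has formal coordinates $zy$, with $y\in k[[z]]^g$. They are thus the values at $z$ and $0$ of the arc $t\mapsto mQ+ty$. These pairs are disjoint, and each has weight $2$. Hence $\partial(\Sigma)\geqslant1/2$, and Proposition \ref{det} gives $m^2\h(P)\geqslant c/d$.
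\endProof

\subsection{Proof of Theorem \ref{th1} and Propositions \ref{ell} \& \ref{all}}\label{smain}

\beginProof (of Theorem \ref{th1}).
We first check that the $\bar K|k$-trace of $A$ vanishes. Otherwise, over a finite extension of $K$, there is a non-zero homomorphism from a constant abelian variety to $A$. After dividing it by a power of Frobenius, we may suppose that its differential is non-zero. We then obtain a non-zero map from a finite pull-back of $\omega$ to a trivial bundle, which contradicts ampleness. It follows that $\h$ vanishes only on torsion points \cite[Th.~9.15]{Co}.

Let $P$ have infinite order. Let $n$ and $P'$ be as in Lemma \ref{trace}, and put $d'=d(P')$. If $\iota(P')>\iota_0$, then $\h(P')\geqslant c/d'$ by Proposition \ref{key}.

If $\iota(P')\leqslant\iota_0$, then $\iota_0P'$ is a reduced point of $A(K^\sep)$ of degree $d'$. Its height is at least $c\,d'^{-\kappa}$ in each of the following situations:
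\begin{itemize}
\item[--] for $\kappa=3$, by Proposition \ref{sep} (a);
\item[--] for $\kappa=2$ in the first and third cases of (b), by Proposition \ref{sep} (b) and (c);
\item[--] for the given $\kappa$ in (c), by hypothesis.
\end{itemize}
Since $\kappa\geqslant2$, we obtain in all these situations
$$
\h(P)=n^{-2}\,\h(P')\geqslant c\,n^{-2}d'^{-\kappa}\geqslant c\,d(P)^{-\kappa}.
$$
The remaining case of (b) follows from Proposition \ref{ell}, which we prove next.
\endProof

\beginProof (of Proposition \ref{ell}).
The statement is invariant under finite extensions of $K$. We may therefore take for $S$ a connected complete modular curve of full level $3$ or $4$, prime to $p$, and for $A$ the universal curve. After a further finite extension, defined over a finite field, $\Aut(\bar K|K)$ acts trivially on $A(\bar K)[p^2]$. Now $\CA$ is semiabelian, $\omega$ is ample, and the hypotheses of Proposition \ref{sep} (c) hold.

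Let $Q$ be $p$-reduced and of infinite order. Applying either Proposition \ref{key} to $Q$ or Proposition \ref{sep} (c) to $\iota_0Q$, we get
\begin{equation}\label{pred}
\h(Q)\geqslant c/d(Q).
\end{equation}

Now let $P$ be any point of infinite order. Among the differences $\tau P-P$ of $p$-power order, with $\tau\in\Aut(\bar K|K)$, choose one of maximal order $p^a$ and call it $T$. The corresponding $\tau$ acts on $A(\bar K)[p^\infty]\simeq\mQ_p/\mZ_p$ by a scalar $\beta\in1+p^2\mZ_p$, and
$$
\tau^rP=P+(1+\beta+\dots+\beta^{r-1})T\qquad(r\geqslant1).
$$
The coefficient of $T$ has the same $p$-adic valuation as $r$. Hence the orbit of $P$ under $\tau$ has $p^a$ elements, and $[p^a]$ sends them all to one point.

Thus $d(p^aP)\leqslant d(P)/p^a$, and $p^aP$ is $p$-reduced by the maximality of $a$. By \eqref{pred},
$$
\h(P)=p^{-2a}\,\h(p^aP)\geqslant\frac{c}{p^a\,d(P)} .
$$
We have just seen that $p^a\leqslant d(P)$. It remains to show that $p^a/\iota(P)$ is bounded.

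The point $\iota(P)T$ lies in $A(K^\sep)$. If $A(K^\sep)$ has a point of order $p^b$, then over $K^\sep$ the curve $A$ is the $b$-th Frobenius twist of its quotient by that point. This implies that $j(A)\in K^{p^b}$, which bounds $b$ because $j(A)\notin k$.
\endProof

\beginProof (of Proposition \ref{all}).
After a finite extension, $\CA$ is semiabelian. Lemma \ref{trace} and Proposition \ref{sep} (a) give $\h(Q)\geqslant c\,d(Q)^{-3}$ for all $Q\in A(K^\sep)$ with $\h(Q)>0$. Taking $Q=\iota(P)P$, we obtain $\h(P)\geqslant c\,\iota(P)^{-2}d(P)^{-3}$.
\endProof

\subsection{Proof of Theorem \ref{th2}}

In this subsection $k=\bar\mF_p$. For every non-zero vector bundle $V$ on $S$ we have
\begin{equation}\label{slopes}
\bar\mu_{\min}(V)\geqslant\mu_{\min}(V)-2q,\qquad\bar\mu_{\max}(V)\leqslant\mu_{\max}(V)+2q .
\end{equation}
Indeed, twist $V$ by a line bundle so that $2q-1<\mu_{\min}\leqslant2q$. The twist is globally generated, so its $\bar\mu_{\min}$ is non-negative. The second inequality follows by duality.

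\begin{lemma}\label{quot}
Suppose that $\CA$ is semiabelian and that $\omega$ is not ample. There is a non-trivial finite flat subgroup scheme $\CH\subset\CA$ of height one such that $\CB=\CA/\CH$ satisfies
$$
\bar\mu_{\max}(\omega_\CB)\leqslant\max\big\{\bar\mu_{\max}(\omega),\ (3p)^{g+1}(2q+1)\big\}.
$$
If $S$ and $\CA$ are defined over a finite field $k_0$, then so is $\CH$.
\end{lemma}

\beginProof (of \ref{quot}).
Put $t_j=(3p)^j(2q+1)$. The bundle $\omega$ has at most $g$ Harder--Narasimhan slopes. So there is $j\in\{0,\dots,g\}$ such that none of them lies in $(t_j,t_{j+1}]$. Let $W$ be the step of the filtration that carries the slopes $>t_{j+1}$. It is defined over $k_0$, because the filtration is canonical. By \eqref{slopes},
\begin{equation}\label{gap}
\bar\mu_{\max}(\omega/W)\leqslant2t_j,\qquad\bar\mu_{\min}(W)>2p\,t_j,
\end{equation}
where a condition on a zero bundle is empty. Since $\omega$ is not ample, $W\neq\omega$.

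Let $\mathfrak h=(\omega/W)^\vee\subset{\rm Lie}(\CA)$. The $p$-th power operation induces a linear map $F_S^*\mathfrak h\to W^\vee$. This map vanishes, because \eqref{gap} gives
$$
\bar\mu_{\min}(F_S^*\mathfrak h)\geqslant-2p\,t_j>\bar\mu_{\max}(W^\vee).
$$
Thus $\mathfrak h$ is a $p$-Lie subalgebra. By \cite[${\rm VII_A}$, 7.2 and 7.4]{SGA3}, it is the Lie algebra of a finite flat subgroup scheme $\CH$ of height one. The quotient $\CB$ is a semiabelian scheme.

Let $I$ and $J$ be the ideals in $\CO_\CA$ of the zero section and of $\CH$. Since $\CA\to\CB$ is flat, $\omega_\CB=J/IJ$. The image of $J$ in $I/I^2=\omega$ is $W$. Locally, choose generators $y_1,\dots,y_g$ of $I$ such that $y_1,\dots,y_r$ lie in $J$ and lift a basis of $W$. A comparison of ranks shows that
$$
J=(y_1,\dots,y_r,y_{r+1}^p,\dots,y_g^p).
$$
Hence the map $y\mapsto y^p$ and the inclusion $J\subset I$ give an exact sequence
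$$
0\to F_S^*(\omega/W)\to\omega_\CB\to W\to0 .
$$
The bound on $\bar\mu_{\max}(\omega_\CB)$ now follows from \eqref{gap}.
\endProof

We first show that (iv) implies (ii). After a finite extension, we may suppose that $\CA$ is semiabelian. Choose a finite field $k_0$ over which $S$ and $\CA$ are defined. If (ii) fails, Lemma \ref{quot} can be applied indefinitely. It yields purely inseparable isogenies
$$
A=A_0\to A_1\to A_2\to\cdots
$$
of degree $>1$, all defined over one global function field. The Hodge bundles of the $A_i$ have bounded $\bar\mu_{\max}$, so their degrees are bounded above.

We now use the finiteness theorem of Zarhin and Moret-Bailly (see \cite[chap.~XI and XII]{MB} or \cite[chap.~V, par.~4]{FC}). Over a global function field, the abelian varieties of a given dimension, with semiabelian reduction and Hodge bundle of bounded degree, fall into finitely many geometric isomorphism classes. So $A_{i,\bar K}\simeq A_{j,\bar K}$ for some $i<j$, and (iv) fails.

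Next suppose that (ii) holds. Theorem \ref{th1} (a) gives (iii). Under either of the two additional hypotheses, Theorem \ref{th1} (b) gives $\Le2$, which in turn implies (iii). For (i), recall from subsection \ref{smain} that an abelian variety with ample Hodge bundle has trivial trace over every finite extension. Thus (i) follows from the remark after Lemma \ref{insep} and the Lang--N\'eron theorem.

Finally suppose that (iv) fails. We show that (i) and (iii) fail as well. Let $B$ be isogenous to $A_{\bar K}$, and let $\psi$ be a purely inseparable self-isogeny of $B$ of degree $>1$. Every non-zero abelian variety over $\bar K$ has a point of infinite order. We may therefore choose a finite extension $K'|K$, over which all these data are defined, such that $\mZ[\psi]$ acts faithfully on
$$
V:=B(K')\otimes\mQ=B(K'^{\,\perf})\otimes\mQ .
$$
The image of $B(K')$ in $V$ is a lattice, by the Lang--N\'eron theorem and because $k=\bar\mF_p$. So the characteristic polynomial of $\psi$ on $V$ has integer coefficients. Its constant term is not $\pm1$, since otherwise $\psi$ would be invertible in $\mZ[\psi]$.

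On the other hand, $\psi$ is bijective on $B(K'^{\,\perf})$. The image $\Lambda$ of this group in $V$ therefore cannot be a lattice. Hence $\Lambda$ is neither finitely generated nor discrete in $V\otimes\mR$. The first fact contradicts (i). The second provides points of infinite order in $B(K'^{\,\perf})$ of arbitrarily small height, which contradicts (iii).
\endProof

\subsection{Proof of Corollary \ref{cor}}

In case (a), we pass to a finite extension over which $\CA$ is semiabelian. The hypotheses are preserved, and they imply that $\bar\mu_{\min}(\omega)>0$ by \cite[Th.~1.2 (b)]{R1}. So Theorem \ref{th1} (a) applies.

In case (b), every self-isogeny of an abelian variety isogenous to $A_{\bar K}$ is multiplication by an integer $n$. Since the $p$-rank is positive, it is purely inseparable only for $n=\pm1$. Thus condition (iv) of Theorem \ref{th2} holds.
\endProof

\end{document}
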